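\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\simq}{\sim_{\mathbb Q}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}\\}

\begin{document}
\title{Plurigenera, volume and the degree of pluricanonical maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for $m\geq 2,$ the $m$-th plurigenus of an $n$-dimensional variety $X$ of general type
is either zero or at least $c\,m^n\vol(X),$ where $c>0$ depends only on $n.$
It follows that the degree of the $m$-canonical map, and more generally the volume of its general fibre,
is bounded in terms of the dimension. Both statements are false for $m=1.$
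For the bicanonical map of a Gorenstein minimal threefold the maximum degree is $16.$

\noindent 2020 MSC: 14E05, 14J40, 14C20.
\end{abstract}

{\bf Keywords:} Variety of general type, Pluricanonical map, Plurigenus, Volume.

\section{Introduction}

Let $X$ be a smooth complex projective variety of general type and dimension $n,$ with plurigenera
$P_m=h^0(X,mK_X)$ and volume $\vol(X)=\lim n!P_m/m^n.$ If $P_m\neq 0,$ let $\phi_m$ be the $m$-canonical map.
When $\phi_m$ is generically finite,
$$\deg(\phi_m)\cdot(P_m-n)\leq m^n\vol(X),$$
so a linear upper bound for the volume in terms of $P_m$ gives a bound for the degree.
For surfaces the Bogomolov--Miyaoka--Yau inequality is such a bound, and this is how Beauville \cite{Be}
obtained $\deg(\phi_1)\leq 36.$

In higher dimension the Miyaoka--Yau inequality no longer controls the plurigenera.
Hacon \cite{Ha} has bounded $\deg(\phi_1)$ for Gorenstein minimal threefolds, and has shown that it is unbounded for
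arbitrary threefolds. Chen and Hacon \cite{CH} have proved that threefolds satisfy $P_m\geq c\,m^3\vol(X)$
for all $m$ above a universal constant.

By Hacon--McKernan \cite{HM}, Takayama \cite{Ta} and Tsuji, $\phi_m$ is birational once $m$ is large in terms of $n.$
This leaves the problem of what can be said uniformly for the small values of $m,$ in particular whether the fibres of $\phi_m$
are birationally bounded. Lacini \cite{La} has proved that they are for threefolds if $m\geq 2$ and for fourfolds if $m\geq 4.$
Here we obtain the linear bound in every dimension and for every $m$ for which it can hold:

\begin{theorem}\label{main}
For each $n$ there is a constant $C_n$ with the following property.
Let $X$ be a smooth projective $n$-fold of general type and $m\geq 2$ be such that $P_m\neq 0.$ Then:
\begin{enumerate}
\item[{\rm (a)}] $m^n\vol(X)\leq C_nP_m;$
\item[{\rm (b)}] if $\phi_m$ is generically finite, then $\deg(\phi_m)\leq (n+1)C_n;$
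\item[{\rm (c)}] the volumes of the irreducible components of a general fibre of $\phi_m$ add up to at most $(n+1)^{n+1}C_n.$
So these components are birationally bounded, and their number is bounded.
\end{enumerate}
\end{theorem}

Neither hypothesis can be removed. Hacon's threefolds rule out $m=1.$
The general hypersurface of degree $46$ in $\mathbb P(4,5,6,7,23)$ is a canonical threefold with $P_2=P_3=0$ \cite{IF},
and its products with curves of genus at least $2$ have $P_2=P_3=0$ and unbounded volume.
On the other hand, Todorov \cite{To} has shown that threefolds of large volume have $P_2\neq 0.$ Thus there is a constant $C$ such that
$$\vol(X)\leq C\,(P_2+1)$$ for every threefold of general type.

To prove (a) we show that, if $|mK_X|$ is not empty, then it has a member through any $c\cdot\vol(X)$ general points.
We first construct a fibration with bounded fibres, from the base loci of divisors with high multiplicity at one point.
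A small multiple of $K_X$ cannot be very singular on a bounded fibre. This lets us build a non-klt locus
with two disjoint parts, one inside a fibre and the other containing the given points.
Kawamata--Viehweg vanishing then gives a section that is not zero on the first part and is zero on the second.

Remark: fibring a variety of large volume by bounded subvarieties, in order to lift sections from them, is an idea of
McKernan \cite{Mc} and Todorov \cite{To}, carried out in all dimensions by Chen and Liu \cite{CL}.
Their extension theorem reduces qualitative questions about $\phi_m$ to the fibres, and offers another approach to (b) and (c).
The main new point here is the count of sections in (a).
Our construction of the fibration follows the differentiation method of Ein--K\"uchle--Lazarsfeld \cite{EKL}, Hwang--Keum \cite{HK} and
Nakamaye \cite{Na}, and uses the successive minima of Ambro and Ito \cite{AI}. The constant $C_n$ is not explicit.

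The volume of a singular variety is that of a resolution, and a point has volume $1.$
We say that a pair $(V,\Delta),$ with $\Delta$ not necessarily effective, is klt along a closed set
if every divisor over $V$ whose centre meets that set has discrepancy $>-1.$
Otherwise we follow the terminology of \cite{KM}.

\section{Known results}

From now on we replace $X$ by its canonical model \cite{BCHM}. So $X$ has canonical singularities,
$K:=K_X$ is an ample $\Q$-Cartier divisor, $\vol(X)=K^n$ and $P_m=h^0(X,\mathcal O_X(mK)).$
For a smooth point $x\in X$ and a real number $t\geq 0,$ define
$$B_x(t):=\bigcap\,\{\Supp D\ :\ D\geq 0,\ D\simq K,\ \mult_xD>t\}.$$
This is $X$ if there is no such divisor. It is a closed set that contains $x$ and grows with $t.$

Fix a countable algebraically closed field $k_0\subset\C$ such that $X$ comes from a variety $X_0$ over $k_0.$
We call a point of $X(\C)$ {\em generic} if it lies on no proper subvariety defined over $k_0.$
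Generic points are dense in every irreducible subvariety that contains one of them.
The group $\Aut(\C/k_0)$ permutes them transitively, and it permutes the sets $B_x(t)$ accordingly. Therefore
$$d(t):=\dim_xB_x(t)$$ is the same for all generic $x.$ The successive minima of $K$ are
$$\varepsilon_i:=\inf\{t\geq 0\ :\ d(t)>n-i\},\ \ \ \ \varepsilon_1\geq\cdots\geq\varepsilon_n.$$

Besides standard facts from \cite{KM} and \cite{BCHM}, we use the following four results.

\begin{enumerate}
\item[(R1)] (\cite{AI}) One has $K^n\leq n!\,\varepsilon_1\cdots\varepsilon_n.$

\item[(R2)] (\cite{HM}, \cite{Ta}) There is an integer $r=r(n)$ such that the $r$-canonical map of every variety of general type
of dimension at most $n$ is birational.

\item[(R3)] For each $V>0$ there is a rational number $0<\delta(V)\leq 1/2,$ depending only on $n$ and $V,$ such that the following holds.
If $F$ is a canonical model of dimension at most $n$ and volume at most $V,$ and $\Delta\simq\nu K_F$ is effective
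with $\nu\leq\delta(V),$ then $(F,\Delta)$ is klt.

Indeed, these canonical models form a bounded family, on which a fixed multiple of the canonical divisor is very ample
(\cite{HM}, \cite{Ta}, \cite{HMX}). Thus the uniform lower bound for log canonical thresholds in \cite[Theorem 1.8]{Bi} applies.

\item[(R4)] Let $D\simq\lambda K$ be effective and $Z\subset X$ be a log canonical centre of $(X,D),$ the pair being log canonical
at the generic point of $Z.$ Then
$$\vol(Z)\leq(1+\lambda)^{\dim Z}\,K^{\dim Z}\cdot Z.$$
This follows from subadjunction (\cite{Ka}, \cite[Theorem 1.1]{FH}): the pullback of $K+D$ to the normalization of $Z$
is the sum of the canonical divisor, an effective divisor and the birational pushforward of a nef divisor.
\end{enumerate}

\section{The fibration}

In this section $t\geq 1$ is a number such that
$$d:=d(t)=d(2t)\ \ \ \ {\rm and}\ \ \ \ 0<d<n.$$
We show that $X$ is birationally fibred by varieties of dimension $d$ and volume at most
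$$V(t):=n!\,\bigl(4(n+1)t\bigr)^n.$$

\step{1}
Let $x$ be generic and $Z$ be an irreducible component of $B_x(t)$ through $x.$ We claim that
\begin{equation}\label{diff}
\mult_ZD\geq\mult_xD-t\ \ \ \ \text{for every effective } D\simq K.
\end{equation}

Write $D=\frac1k{\rm div}(\sigma),$ with $kK$ Cartier and
$\sigma\in H^0(X,kK)=H^0(X_0,kK)\otimes_{k_0}\C.$
A derivation $\partial$ of $\C$ over $k_0$ acts on this space through the second factor.
In a trivialization defined over $k_0$ it acts as a derivation of $\mathcal O_X,$
so it lowers the order of vanishing at $x$ by at most $1.$

Let $(\mathcal O,\mathfrak m,\kappa)$ be the local ring of $X$ along $Z.$ Since $Z$ contains a generic point,
$\mathcal O$ is regular and is a localization of $k_0(X_0)\otimes_{k_0}\C.$
The extension $\kappa/k_0(X_0)$ is separable, hence the map
$$\mathfrak m/\mathfrak m^2\longrightarrow\Omega_{\mathcal O/k_0(X_0)}\otimes\kappa=\Omega_{\C/k_0}\otimes_\C\kappa$$
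is injective. So the linear forms $\mathfrak m/\mathfrak m^2\rightarrow\kappa$ induced by the derivations $\partial$ span the dual space.
If $\ord_Z\sigma>0,$ one of the corresponding partial derivatives of the initial form of $\sigma$ is not zero,
and for this derivation $\ord_Z\partial\sigma=\ord_Z\sigma-1.$

After $\ord_Z\sigma$ derivations we get a section $\sigma'$ that does not vanish on $Z.$
As $Z\subset B_x(t),$ we have $kt\geq\ord_x\sigma'\geq\ord_x\sigma-\ord_Z\sigma,$ which is (\ref{diff}).

\step{2}
Now choose $Z$ of dimension $d.$ Since $d(2t)=d,$ it is also a component of $B_x(2t).$
Let $z\in Z$ be a generic point of $X$ that lies on no other component of $B_x(2t).$
By (\ref{diff}), $\mult_xD>2t$ implies $\mult_zD>t,$ thus $B_z(t)\subset B_x(2t).$
But $B_z(t)$ has dimension $d$ at $z,$ so $Z$ is the only component of $B_z(t)$ through $z.$

By transitivity, for every generic $x$ the set $B_x(t)$ has a unique component $Z_x$ through $x.$
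We have just seen that $Z_z=Z_x$ for a dense set of points $z\in Z_x.$
By uniqueness $Z_x$ is defined over $k_0(x),$ hence $x\mapsto[Z_x]$ is given by a rational map,
defined over $k_0,$ from $X$ to its Hilbert scheme. Resolving this map and its image we obtain
$$X\xleftarrow{\ \pi\ }X'\xrightarrow{\ f\ }Y,$$
defined over $k_0,$ with $X',Y$ smooth and projective, $\pi$ birational and $f$ surjective.
We identify the generic points of $X$ and of $X'.$

Let $F$ be the fibre of $f$ through a generic point $x.$ It is smooth, and generic points are dense in each of its components.
A generic point $z$ is in $F$ if and only if $Z_z=Z_x.$ These points lie on $Z_x$ and are dense in it.
Therefore $F$ is irreducible and $\pi$ maps it birationally onto $Z:=Z_x.$

\step{3}
We show that $\vol(F)\leq V(t).$ Put $j:=n-d.$ Our assumption on $t$ gives $\varepsilon_j\geq 2t$ and $\varepsilon_{j+1}\leq t.$

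For $i=1,\ldots,j$ the set $B_x(3\varepsilon_i/4)$ has dimension at most $n-i$ at $x.$
So we can choose, one after the other, effective divisors $D_1,\ldots,D_j\simq K$ that meet properly at $x$
and satisfy $\mult_xD_i>3\varepsilon_i/4.$ By (\ref{diff}),
$$\mult_ZD_i\geq 3\varepsilon_i/4-t\geq\varepsilon_i/4.$$
Hence $Z$ is a component of their intersection, with intersection multiplicity at least $4^{-j}\varepsilon_1\cdots\varepsilon_j.$
Intersect the $D_i$ in turn, each time discarding the components that miss $x.$ Since $K$ is ample, this and (R1) give
$$4^{-j}\varepsilon_1\cdots\varepsilon_j\ K^d\cdot Z\leq K^n\leq n!\,\varepsilon_1\cdots\varepsilon_j\,t^d.$$
Thus $K^d\cdot Z\leq n!\,(4t)^n.$

Take finitely many sections of a Cartier multiple $kK,$ of order $>2kt$ at $x,$ whose common zero set is $B_x(2t).$
By (\ref{diff}) their base ideal has order at least $k$ along $Z,$ so its log canonical threshold $c$ at the generic point of $Z$ is at most $n/k.$
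Let $D$ be $c$ times the average of more than $c$ general members of the linear system that they span.
Then $(X,D)$ is log canonical at the generic point of $Z,$ and $Z$ is a log canonical centre because it is a component of the base locus.
As $D\simq ckK$ and $ck\leq n,$ we get from (R4) that
$$\vol(F)\leq(n+1)^n\,K^d\cdot Z\leq V(t).$$

\step{4}
Write $K_{X'}=\pi^*K+E,$ with $E\geq 0$ exceptional, and $F_y:=f^{-1}(y).$
We claim that, for $\delta:=\delta(V(t)),$ there is a dense open set $Y^0\subset Y,$ over which $f$ is smooth with irreducible fibres, such that:
\begin{enumerate}
\item[$(*)$] if $y\in Y^0,$ if $\Delta\simq\nu K$ is effective with $\nu\leq\delta,$ and if $F_y\not\subset\Supp\pi^*\Delta,$
then $(X',\pi^*\Delta-E)$ is klt along $F_y.$
\end{enumerate}

Since $K_{X'}$ is big, $X'$ has a relative canonical model $X^c\rightarrow Y.$
Replacing $X'$ by a higher model, we may assume that $q:X'\rightarrow X^c$ is a morphism.
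Write $K_{X'}=q^*K_{X^c}+E^c,$ with $E^c\geq 0$ exceptional for $q.$
The divisor $E^c-E=\pi^*K-q^*K_{X^c}$ is $q$-nef, so $E\geq E^c$ by the negativity lemma.

Choose $Y^0$ so that, over it, $f$ is smooth with irreducible fibres, $\Supp E$ contains no fibre, $X^c$ is flat,
and the fibre $X^c_y$ is the canonical model of $F_y.$ All these fibres have the same volume, which is at most $V(t)$ by Step 3.

Let $y$ and $\Delta$ be as in $(*).$ The effective divisor $\pi^*\Delta+\nu(E-E^c)$ is $\Q$-linearly equivalent to $\nu q^*K_{X^c}.$
So it equals $q^*\Delta^c$ for an effective $\Delta^c\simq\nu K_{X^c},$ whose support does not contain $X^c_y.$
By (R3) the pair $(X^c_y,\Delta^c|_{X^c_y})$ is klt.
Inversion of adjunction \cite[Theorem 5.50]{KM}, applied one at a time to local coordinates of $Y$ at $y,$
shows that $(X^c,\Delta^c)$ is klt along $X^c_y.$ Equivalently, $(X',q^*\Delta^c-E^c)$ is klt along $F_y.$
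Since $$\pi^*\Delta-E\leq q^*\Delta^c-E^c,$$ this proves $(*).$

\medskip
We also need the trivial fibration, with fibres of dimension $0:$ here $X'=Y$ is a resolution of $X,$ $f$ is the identity
and $Y^0$ is the complement of $\Supp E.$ In this case $(*)$ holds for every $\delta.$

\section{The inequality}

We fix $m\geq 2$ with $P_m\neq 0,$ and a divisor $S\in|mK|.$
We regard the elements of $H^0(X,\mathcal O_X(S))$ as rational functions.

\subsection{Counting sections}

Let $T,\mu>0$ be rational numbers and $\lambda:=n/T.$
Suppose that $d(T)<n,$ that we have a fibration $f:X'\rightarrow Y$ as above with fibres of dimension $d(T)$ that satisfies $(*),$ and that
\begin{equation}\label{cond}
\lambda+\mu\leq\delta,\ \ \ \ \ \lambda+\mu<m-1.
\end{equation}
We are going to show that
\begin{equation}\label{count}
\mu^nK^n\leq n^nP_m.
\end{equation}

\step{5}
Choose $\ell:=P_m$ smooth points $p_1,\ldots,p_\ell\in X\setminus\Supp S$ such that no nonzero element of $H^0(X,\mathcal O_X(S))$ vanishes at all of them.
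Suppose that (\ref{count}) is false. Vanishing to order $kn/\mu$ at these points imposes asymptotically at most
$\ell(kn/\mu)^n/n!$ conditions on $|kK|,$ while $h^0(X,kK)$ is asymptotic to $k^nK^n/n!.$
So there is an effective divisor
$$G\simq\mu K\ \ \ \ {\rm with}\ \ \ \ \mult_{p_i}G\geq n,\ \ i=1,\ldots,\ell.$$

Shrink $Y^0$ so that $\Supp\pi^*G$ contains no fibre over it.
Then choose a generic point $x\notin\Supp S$ with $y_0:=f(x)\in Y^0.$
It is essential that $x$ is chosen after $G.$

Take sections $\sigma_1,\ldots,\sigma_s$ of a Cartier multiple $kK,$ of order $>kT$ at $x,$ whose common zero set is $B_x(T).$
Let $\mathfrak a$ be their base ideal and $D_i:=\frac1k{\rm div}(\sigma_i).$ The set
$$\Sigma:=\{y\in Y^0\ :\ F_y\subset\pi^{-1}(B_x(T))\}$$
is closed in $Y^0.$ It has no component of positive dimension through $y_0,$ because $\dim_xB_x(T)=\dim F_{y_0}.$
Hence $y_0$ has an open neighbourhood $U\subset Y^0$ with $U\cap\Sigma\subset\{y_0\}.$

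\step{6}
Let $\rho:W\rightarrow X$ be a log resolution of $\mathfrak a,$ $G$ and $S$ that factors through $X'.$
Write $K_W=\rho^*K+E_W$ and $\mathfrak a\mathcal O_W=\mathcal O_W(-R),$ and define
$$\Theta:=\frac{\lambda}{k}R+\rho^*G-E_W.$$
Let $\Gamma$ be a prime divisor with coefficient at least $1$ in $\Theta.$
We claim that its image in $Y$ either is $\{y_0\}$ or does not contain $y_0.$

Let $y\in U\setminus\{y_0\}.$ Then $F_y\not\subset\Supp\pi^*D_i$ for some $i,$ so $(*)$ applies to $\Delta=\lambda D_i+G.$
Since $\Theta\leq\rho^*\Delta-E_W,$ the centre of $\Gamma$ on $X'$ does not meet $F_y.$
Thus the image of $\Gamma$ is an irreducible closed set that meets the open set $U$ at most in $y_0.$ This gives the claim.

Now write
$$\lceil\rho^*S-\Theta\rceil=A-N,$$
with $A,N$ effective and without common components. Notice that $\rho_*A\leq S.$
Every component of $N$ has coefficient at least $1$ in $\Theta.$
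Conversely, a prime divisor with coefficient at least $1$ in $\Theta$ is a component of $N$ if it is not in $\Supp\rho^*S.$
By the claim, $$N=N_1+N_2,$$ where $N_1$ is mapped to $y_0$ and the supports of $N_1$ and $N_2$ are disjoint.

We have $N_1\neq 0.$ Indeed $\frac{\lambda}{k}\ord_x\mathfrak a>n,$ so some $\Gamma$ as above has $x\in\rho(\Gamma).$
It is not in $\Supp\rho^*S,$ and its image in $Y$ contains $y_0.$

Moreover each $p_i$ lies on the image of a component of $N_2.$
Indeed $(X,G)$ is not klt at $p_i,$ so there is a prime divisor $\Gamma$ with coefficient at least $1$ in $\rho^*G-E_W$
and with $p_i\in\rho(\Gamma).$ It is a component of $N$ because $p_i\notin\Supp S.$
By $(*)$ for $\Delta=G,$ its centre on $X'$ does not meet $F_{y_0}.$

\step{7}
The $\Q$-divisor
$$\rho^*S-\Theta-K_W\simq(m-1-\lambda-\mu)\,\rho^*K+\frac{\lambda}{k}\,(k\rho^*K-R)$$
is nef and big, by (\ref{cond}) and because $k\rho^*K-R$ is free.
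Kawamata--Viehweg vanishing gives $H^1(W,A-N)=0,$ so the restriction
$$H^0(W,A)\longrightarrow H^0(N_1,A|_{N_1})\oplus H^0(N_2,A|_{N_2})$$
is surjective. Lifting $(1,0)$ we find a rational function $\varphi$ such that
$$\varphi-1\in H^0(W,A-N_1),\ \ \ \ \ \varphi\in H^0(W,A-N_2).$$
Since $N_1\neq 0$ has no component in common with $A,$ the first condition shows that $\varphi\neq 0.$
Since $\rho_*A\leq S,$ we have $\varphi\in H^0(X,\mathcal O_X(S)).$
This function is regular at $p_i$ and vanishes along a divisor whose image contains $p_i,$ hence $\varphi(p_i)=0$ for all $i.$
This contradicts the choice of the points, and proves (\ref{count}).

\subsection{The case $m>4nr+2$}

\step{8}
By (R2), $\phi_r$ is an embedding near a generic point $x.$ So $x$ is isolated in the intersection of the members of $|rK|$ through it,
and $d(T)=0$ for $T:=1/(2r).$ We use the trivial fibration, with $\lambda=2nr$ and $\mu=m/2.$
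Then (\ref{cond}) holds, and (\ref{count}) gives $$m^nK^n\leq(2n)^nP_m.$$

\subsection{The case $2\leq m\leq 4nr+2$}

\step{9}
Define rational numbers, depending only on $n,$ by
$$t_0:=1,\ \ \ \ \delta_i:=\delta(V(t_i)),\ \ \ \ t_{i+1}:=\max\{2t_i,\,2n/\delta_i\},\ \ \ \ \mu:=\frac12\min_{0\leq i\leq n}\delta_i.$$
The $n+2$ integers $d(t_0)\leq\cdots\leq d(t_{n+1})$ lie between $0$ and $n.$ So for some $i\leq n$ we have
$$d:=d(t_i)=d(2t_i)=d(t_{i+1}).$$

If $d=n,$ then $\varepsilon_1\leq t_i,$ and (R1) gives $K^n\leq n!\,t_n^n\leq n!\,t_n^nP_m.$

If $0<d<n,$ we take the fibration of Section 3 for $t=t_i,$ and if $d=0$ we take the trivial one.
In both cases $(*)$ holds with $\delta=\delta_i.$ For $T:=t_{i+1}$ we have
$$\lambda+\mu\leq\delta_i\leq 1/2<m-1,$$
so (\ref{count}) gives $K^n\leq(n/\mu)^nP_m.$

Therefore Theorem \ref{main}(a) holds with
$$C_n:=(4nr+2)^n\max\{n!\,t_n^n,\ (n/\mu)^n\}.$$

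\section{The degree and the fibres of $\phi_m$}

Let $k$ be the dimension of the image of $\phi_m.$ This image is not contained in a hyperplane of $\mathbb P^{P_m-1},$
so $P_m\geq k+1$ and its degree is at least
$$P_m-k\geq\frac{P_m}{k+1}\geq\frac{P_m}{n+1}.$$
Let $\Phi_1,\ldots,\Phi_e\subset X$ be the closures of the components of a general fibre.
Take a resolution $\rho:W\rightarrow X$ on which the moving part $M$ of $|mK|$ is free.
Both $M$ and $\rho^*K$ are nef and $m\rho^*K-M$ is effective, thus $M^k\cdot(\rho^*K)^{n-k}\leq m^kK^n.$ With (a) we get
\begin{equation}\label{fib}
\sum_iK^{n-k}\cdot\Phi_i\leq\frac{(n+1)\,m^kK^n}{P_m}\leq\frac{(n+1)\,C_n}{m^{n-k}}.
\end{equation}
For $k=n$ the left-hand side is $\deg(\phi_m),$ and this is (b).

If $0<k<n,$ take $k$ general hyperplanes through the image point of the fibre.
The corresponding members of $|mK|$ are smooth and meet transversally at the generic point of $\Phi_i,$
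so $\Phi_i$ is a log canonical centre of their sum. By (R4),
$$\vol(\Phi_i)\leq(1+km)^{n-k}\,K^{n-k}\cdot\Phi_i.$$
For $k=0$ and $k=n$ this is trivially true. Since $1+km\leq(n+1)m,$ we obtain from (\ref{fib}) that
$$\sum_i\vol(\Phi_i)\leq(n+1)^{n+1}C_n.$$
The $\Phi_i$ are of general type, hence of volume at least $r^{-n}$ by (R2). So their number is bounded,
and they are birationally bounded by \cite{HM}, \cite{Ta}. This proves (c).

\section{Gorenstein minimal threefolds}

In one case the best bound in (b) comes directly from Riemann--Roch.
Let $X$ be a Gorenstein minimal threefold of general type with generically finite bicanonical map.
We have $P_2=\frac12K^3+3\chi(\omega_X),$ and $\chi(\omega_X)\geq 1$ by \cite{Mi}. Thus
$$\deg(\phi_2)\leq\frac{8K^3}{P_2-3}\leq 16.$$
A minimal surface with $p_g=q=1$ and $K^2=2$ has $P_2=3$ and a free bicanonical system \cite{Ca},
so its bicanonical map has degree $8.$ Its product with a curve of genus $2$ is a smooth minimal threefold with $\deg(\phi_2)=16.$

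\begin{thebibliography}{BCHM}

\bibitem[AI]{AI} F. Ambro, A. Ito, {\em Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem[Be]{Be} A. Beauville, {\em L'application canonique pour les surfaces de type g\'en\'eral}, Invent. Math. 55 (1979).

\bibitem[Bi]{Bi} C. Birkar, {\em Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, {\em Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Ca]{Ca} F. Catanese, {\em On a class of surfaces of general type}, in: Algebraic Surfaces, CIME 1977, Liguori, 1981.

\bibitem[CH]{CH} J. A. Chen, C. Hacon, {\em On the geography of threefolds of general type}, J. Algebra 321 (2009).

\bibitem[CL]{CL} M. Chen, H. Liu, {\em A lifting principle for canonical stability indices of varieties of general type}, J. Reine Angew. Math. (2024).

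\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, {\em Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[FH]{FH} O. Fujino, K. Hashizume, {\em Adjunction and inversion of adjunction}, Nagoya Math. J. 249 (2023).

\bibitem[Ha]{Ha} C. Hacon, {\em On the degree of the canonical maps of 3-folds}, Proc. Japan Acad. Ser. A 80 (2004).

\bibitem[HM]{HM} C. Hacon, J. McKernan, {\em Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. 166 (2006).

\bibitem[HMX]{HMX} C. Hacon, J. McKernan, C. Xu, {\em Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. 20 (2018).

\bibitem[HK]{HK} J.-M. Hwang, J. Keum, {\em Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem[IF]{IF} A. R. Iano-Fletcher, {\em Working with weighted complete intersections}, in: Explicit Birational Geometry of 3-folds, Cambridge Univ. Press, 2000.

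\bibitem[Ka]{Ka} Y. Kawamata, {\em Subadjunction of log canonical divisors II}, Amer. J. Math. 120 (1998).

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, {\em Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.

\bibitem[La]{La} J. Lacini, {\em Boundedness of fibers for pluricanonical maps of varieties of general type}, Internat. J. Math. (2023).

\bibitem[Mc]{Mc} J. McKernan, {\em Boundedness of log terminal Fano pairs of bounded index}, arXiv:math/0205214.

\bibitem[Mi]{Mi} Y. Miyaoka, {\em The Chern classes and Kodaira dimension of a minimal variety}, in: Algebraic Geometry, Sendai 1985, North-Holland, 1987.

\bibitem[Na]{Na} M. Nakamaye, {\em Seshadri constants at very general points}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[Ta]{Ta} S. Takayama, {\em Pluricanonical systems on algebraic varieties of general type}, Invent. Math. 165 (2006).

\bibitem[To]{To} G. Todorov, {\em Pluricanonical maps for threefolds of general type}, Ann. Inst. Fourier 57 (2007).

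\end{thebibliography}

\end{document}
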